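\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\pq}{\preccurlyeq}

\title[Strong approximation for balanced RWRE]{Strong approximation and the optimal
Berry--Esseen rate for non-elliptic random walk in i.i.d.\ balanced random environment}
\author{Claude}
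\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Berger and Deuschel proved a quenched invariance principle for the random walk in an
i.i.d., balanced, genuinely $d$-dimensional environment, without any ellipticity. Under
the same hypotheses we show that, in almost every environment, the walk can be coupled
with a Brownian motion so that up to time $n$ the two paths are within a power of
$\log n$ of each other. We also prove a quenched Berry--Esseen bound with the optimal rate
$n^{-1/2}$ in every dimension $d\ge2$, with a random constant that has stretched
exponential tails, and a quenched local limit theorem with a rate. The proof combines
large-scale regularity, concentration and a dyadic coupling.
\end{abstract}

\maketitle

\section{Introduction}

We study the speed of convergence in the invariance principle for a random walk in a
balanced random environment on $\Z^d$, $d\ge2$. An \emph{environment} $\omega$ assigns to
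each site $x$ a probability measure $\omega(x,\cdot)$ on $\{\pm e_i\}_{i=1}^d$. We take
these measures to be i.i.d., and write $P$ for the law of $\omega$ and $E$ for the
corresponding expectation. Under the \emph{quenched law} $P^x_\omega$, the walk $(X_n)$
starts at $x$ and steps from $z$ to $z+e$ with probability $\omega(z,e)$. We extend it to
real times by linear interpolation, and put $X^N_t=N^{-1/2}X_{Nt}$ and
$p_n(x,y)=P^x_\omega(X_n=y)$.

\begin{definition}
The law $P$ is \emph{balanced} if $\omega(0,e_i)=\omega(0,-e_i)$ almost surely for every
$i$. It is \emph{genuinely $d$-dimensional} if $P(\omega(0,e_i)>0)>0$ for every $i$.
\end{definition}

The following is our only assumption.

\begin{assumption}\label{ass}
$P$ is i.i.d., balanced and genuinely $d$-dimensional.
\end{assumption}

For instance, every site may choose one coordinate axis at random and allow steps only
along that axis. In such an environment a positive fraction of the sites cannot be entered
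at all.

Under Assumption \ref{ass}, Berger and Deuschel \cite{BD} proved that for $P$-a.e.\
$\omega$ the law of $X^N$ under $P^0_\omega$ converges to that of a Brownian motion $W$
whose covariance matrix $\Sigma$ is deterministic, diagonal and non-degenerate. They also
showed that the environment seen from the walker has a unique invariant probability
measure $Q\ll P$. Before that, the invariance principle had been obtained by Lawler
\cite{Law} for uniformly elliptic environments and by Guo and Zeitouni \cite{GZ} for
elliptic ones.

Rates of convergence are known under uniform ellipticity. Guo, Peterson and Tran \cite{GPT}
proved a Berry--Esseen bound with an unspecified algebraic rate. The best explicit rates we
know of are those of Guo and Tran \cite{GT}: $n^{-1/10}$ for $d=2$, $n^{-3/20}$ for $d=3$,
and $n^{-1/5}$ for $d\ge4$, with a logarithmic correction for $d=4$. Sharp rates for the
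Dirichlet problem are in \cite{GT,GST}. Still under uniform ellipticity, Deuschel and Guo
\cite{DG} proved a local limit theorem, and Armstrong, Fehrman and Lin \cite{AFL} proved
one with an algebraic rate for diffusions. Huang and Ma \cite{HM} treat degenerate
diffusions whose inverse ellipticity has a $d$-th moment.

Under Assumption \ref{ass} alone, Berger, Cohen, Deuschel and Guo \cite{BCDG} and Berger
and Criens \cite{BC} established Harnack inequalities. They also showed that the
homogenization error is smaller than any fixed $\eps$ with high probability. These results
give no rate of decay for the error, and the local limit theorem is left open in \cite{BC}.

Our main result strengthens the invariance principle of \cite{BD} to an approximation of
the type that Koml\'os, Major and Tusn\'ady \cite{KMT} found for sums of independent
variables (see \cite{Zai} for the multidimensional case).

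\begin{theorem}\label{thm:strong}
There are constants $c,C>0$ such that the following holds for $P$-a.e.\ $\omega$.
\begin{enumerate}
\item The walk under $P^0_\omega$ can be coupled with $W$ so that almost surely
\[
\sup_{t\le n}|X_t-W_t|=O\big((\log n)^C\big).
\]
\item For all large $N$, the Prokhorov distance between the laws of $X^N$ and $W$ on
$C([0,1],\R^d)$ is at most $N^{-1/2}(\log N)^C$.
\item Under any coupling, almost surely $\sup_{t\le n}|X_t-W_t|\ge c\log n$ for all large
$n$.
\end{enumerate}
\end{theorem}

Thus the approximation is optimal up to the value of $C$, which we do not determine. For
the position at a single time the logarithms can be removed. Let $\PP_k$ be the class of
intersections of at most $k$ half-spaces of $\R^d$, and let
\[
D_n(\omega)=\sup_{S\in\PP_k}\big|P^0_\omega(X_n/\sqrt n\in S)-\Pr(W_1\in S)\big|.
\]
For $k=d$ this controls the multivariate distribution function and all one-dimensional
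marginals.

\begin{theorem}\label{thm:BE}
Fix $k\ge1$. There are $c,C>0$ such that for all $n\ge1$ and $u\ge0$,
\[
P\big(D_n>u\,n^{-1/2}\big)\le Ce^{-u^c},
\]
while $D_n\ge cn^{-1/2}$ in every environment. If $d\ge3$, then $P$-almost surely
$D_n\le Cn^{-1/2}$ for all large $n$.
\end{theorem}

For the third result, write $x\equiv t$ if $x_1+\dots+x_d$ has the parity of $t$. Let
$\varphi_t$ be the density of $W_t$, and put
\[
g_t(x,y)=2\varphi_t(y-x)\one_{\{y-x\equiv t\}},\qquad
\rho(y)=\frac{dQ}{dP}\big(\omega(y+\cdot\,,\cdot)\big).
\]

\begin{theorem}\label{thm:LLT}
There are $c,C>0$ such that $P(\rho(0)>u)\le Ce^{-u^c}$ for all $u\ge0$ and, $P$-almost
surely, for all large $n$,
\[
\sup_y\big|p_n(0,y)-\rho(y)g_n(0,y)\big|\le\frac{(\log n)^C}{n^{(d+1)/2}},\qquad
\sum_y\big|p_n(0,y)-\rho(y)g_n(0,y)\big|\le\frac{(\log n)^C}{\sqrt n}.
\]
\end{theorem}

As far as we know, Theorems \ref{thm:strong} and \ref{thm:BE} are new even for uniformly
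elliptic environments. The closest result to Theorem \ref{thm:strong} that we know concerns
a different model. Gu, Su and Xu \cite{GSX} couple the walk on a supercritical percolation
cluster with Brownian motion with error $n^{1/3+o(1)}$, using a local limit theorem and
optimal transport.

Several ideas in the proof come from earlier work. Regularity is inherited from the
limiting equation by an iteration over scales, as in Avellaneda and Lin \cite{AvL}. Second
derivative bounds are fed into an Efron--Stein inequality, as in Armstrong and Lin
\cite{AL} and in \cite{GT}. The invariant density is recovered from the mass of the heat
kernel, as in \cite{AFL}. The papers \cite{AL,GT,AFL} start from an algebraic rate of
homogenization, which is not available here. We start instead from regularity estimates
that lose a factor $t^\eps$, and these need no rate. They suffice to show that the annealed
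kernels almost form a convolution semigroup. This gives a rate, which in turn removes the
loss. The final coupling follows the dyadic scheme of \cite{KMT}, with the quantile
transform replaced by a transport estimate in the spirit of \cite{AKT}.

Section \ref{sec:prelim} collects notation and the two estimates that we take from
\cite{BCDG,BC}. Section \ref{sec:reg} contains the regularity estimates, and Section
\ref{sec:conc} the concentration bounds and the bootstrap. Theorems \ref{thm:BE},
\ref{thm:LLT} and \ref{thm:strong} are proved in Sections \ref{sec:BE}, \ref{sec:LLT} and
\ref{sec:strong}, respectively.

\section{Notation and preliminary estimates}\label{sec:prelim}

In this section we fix notation and put two known theorems into the form in which we use
them. Constants $c,C$ may change from line to line. They depend on $d$ and $P$, and on $k$
and $\eps$ when these are present. In upper bounds, $\log t$ stands for $\max(1,\log t)$.

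\subsection{Kernels}
Let $T_t$ and $G_t$ be the operators with kernels $p_t$ and $g_t$, and let $G_0$ be the
identity. For a signed measure $\sigma$ we write $\sigma T_t(y)=\sum_x\sigma(x)p_t(x,y)$.
Put
\[
V_t(x)=E^x_\omega\big[(X_t-x)(X_t-x)^{\mathsf T}\big],\qquad K_{s,t}=(T_s-G_s)T_t .
\]
The operator $K_{s,t}$ is the error made by replacing the first $s$ out of $s+t$ steps by
a Gaussian step.

The walk is a martingale with unit steps. Hence $V_t(x)$ is diagonal with trace $t$, and
Azuma's inequality gives, in every balanced environment,
\begin{equation}\label{eq:azuma}
P^x_\omega(|X_t-x|\ge r)\le Ce^{-cr^2/t},\qquad
E^x_\omega e^{\lambda|X_t-x|/\sqrt t}\le C_\lambda .
\end{equation}
The same bounds hold for the kernel $g_t$. It also follows that
$\operatorname{tr}\Sigma=1$.

A \emph{parity class} is one of the sets $\{x\equiv0\}$, $\{x\equiv1\}$. By Poisson
summation, for a parity class $\LL$, $u\in\R^d$ and $v\ge1/2$,
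\begin{equation}\label{eq:poisson}
2\sum_{z\in\LL}\varphi_v(z-u)=1+O(e^{-cv}).
\end{equation}
So the row and column sums of $g_t$ are $1+O(e^{-ct})$, and completing the square gives
\begin{equation}\label{eq:semi}
\sum_zg_s(x,z)g_t(z,y)=g_{s+t}(x,y)\big(1+O(e^{-c\min(s,t)})\big).
\end{equation}

\subsection{Stretched exponential tails}
For a random variable $F$ and a number $a\ge0$, we write $F\pq a$ if
$\|F\|_{L^p(P)}\le(Cp)^Ca$ for all $p\ge1$. For a family of such bounds, $C$ is understood
to be uniform. An equivalent condition is $P(|F|>ua)\le Ce^{-u^c}$ for all $u\geq0$.

By the inequalities of Minkowski and H\"older, such bounds can be summed, and boundedly
many of them can be multiplied. Using $p\ge\log N$, one sees that
\begin{equation}\label{eq:max}
F_1,\dots,F_N\pq a\quad\Longrightarrow\quad\max_i|F_i|\pq a(\log N)^C.
\end{equation}

Let $\omega'$ be obtained from $\omega$ by resampling the site $w$ independently, and put
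$\partial_wF=F(\omega')-F(\omega)$. If $F$ and $F'$ depend on finitely many sites, then
\begin{gather}
\partial_wF\pq a_w\text{ for all }w\quad\Longrightarrow\quad
F-EF\pq\Big(\sum_wa_w^2\Big)^{1/2},\label{eq:ES}\\
|\Cov(F,F')|\le\sum_w\|\partial_wF\|_{L^2}\|\partial_wF'\|_{L^2}.\label{eq:cov}
\end{gather}
To see this, reveal the sites one at a time. The martingale difference of $F$ at $w$ is a
conditional expectation of $-\partial_wF$. Then \eqref{eq:ES} follows from Burkholder's
inequality, whose constant is at most $p$ for $p\ge2$, and \eqref{eq:cov} follows from the
orthogonality of martingale differences.

\subsection{Two known estimates}
Let $U_R=\{x\in\Z^d:|x|<R\}$, and let $O_R$ be the set of points of $U_R$ all of whose
neighbors are in $U_R$. The next two statements are special cases of the cited theorems,
which are numbered as in the arXiv versions.

\begin{theorem}[{\cite[Theorem 1.4]{BCDG}}]\label{thm:BCDG}
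Let $F$ be a quadratic form with $\sum_i\Sigma_{ii}\partial_i^2F=0$, and let $\eps>0$. With
probability at least $1-Ce^{-R^c}$, the function $u$ with $T_1u=u$ in $O_R$ and $u=F$
outside $O_R$ satisfies $|u-F|\le\eps R^2$.
\end{theorem}

A function $u$ is \emph{caloric} at $(x,\tau)$ if
$u(x,\tau)=\sum_e\omega(x,e)u(x+e,\tau+1)$.

\begin{theorem}[{\cite[Theorem 2.6]{BC}}]\label{thm:BC}
There is $H<\infty$ such that for all large $R$ the following holds with probability at
least $1-e^{-R^c}$. Let $u\ge0$ be caloric in $U_{2R}\times[0,4R^2)$, and let $\Theta$ be
$\{(x,\tau):x\equiv\tau\}$ or its complement. Suppose that $\max u\le2^R\min u$, where the
extrema are over the points of $\Theta$ in this cylinder and its parabolic boundary. Then
\[
\max_{\Theta\cap(U_R\times(2R^2,3R^2))}u\le H\min_{\Theta\cap(U_R\times(0,R^2))}u .
\]
\end{theorem}

We use these theorems only through the following two lemmas.

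\begin{lemma}\label{lem:cov}
For every fixed $\xi>0$ we have $P(|V_t(0)-t\Sigma|>\xi t)\le Ce^{-t^c}$, with constants
depending on $\xi$.
\end{lemma}

\begin{proof}
Take $F(x)=x_i^2/\Sigma_{ii}-x_j^2/\Sigma_{jj}$ and $R=M\sqrt t$, and let $\tau$ be the
exit time from $O_R$. On the event of Theorem \ref{thm:BCDG}, optional stopping gives
$|E^0_\omega F(X_{t\wedge\tau})|\le2\eps M^2t$. Also $|T_1F-F|\le C$, and
$P^0_\omega(\tau\le t)\le CM^{-2}$ by Doob's inequality. Therefore
$|E^0_\omega F(X_t)|\le(2\eps M^2+CM^{-2})t$.

Choose $M$ large and then $\eps$ small. The numbers $V_t(0)_{ii}/(t\Sigma_{ii})$ are then
as close to one another as we wish. Their average with weights $\Sigma_{ii}$ equals $1$,
and the lemma follows.
\end{proof}

The second lemma is a form of the oscillation inequality of \cite{BC}. We include its
standard derivation.

\begin{lemma}\label{lem:holder}
There is $\alpha\in(0,1]$ such that the following holds with probability at least
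$1-Ce^{-t^c}$. For all $|f|\le1$, all $\delta\in[t^{-1/4},1]$ and all $x\equiv0$ with
$|x|\le\delta\sqrt t$, we have $|T_tf(x)-T_tf(0)|\le C\delta^\alpha$.
\end{lemma}

\begin{proof}
Let $t$ be large, and let $o(r)$ be the oscillation of $T_sf(x)$ over
$\{|x|\le r,\ |s-t|\le r^2,\ x\equiv s-t\}$. For an integer $r\in[t^{1/4},\sqrt t/5]$, put
$R=2r$ and $u(x,\tau)=T_{t+r^2+1-\tau}f(x)$, and let $\Theta$ be the corresponding class.
Let $m$ and $M$ be the extrema of $u$ over the points of $\Theta$ in the cylinder of
Theorem \ref{thm:BC} and its boundary. Then $M-m\le o(5r)$.

Replacing $f$ by $-f$ if necessary, we may assume that $u\ge(m+M)/2$ at some point of
$\Theta\cap(U_R\times(2R^2,3R^2))$. Apply Theorem \ref{thm:BC} to $u-m+(M-m)/(4H)$, set to
zero off $\Theta$. The growth condition holds because $4H+1\le2^R$. We get
$u\ge m+(M-m)/(4H)$ on $\Theta\cap(U_R\times(0,R^2))$, and this set contains the one that
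defines $o(r)$. Hence $o(r)\le(1-1/(4H))\,o(5r)$. Take a union bound over $r$ and iterate.
\end{proof}

\section{A heat kernel bound and a second difference bound}\label{sec:reg}

In this section we prove the two regularity estimates on which the rest of the paper is
based. Let $\DD_w$ be the set of signed measures $\sigma$ that are supported within
distance $2$ of $w$ on a single parity class, and satisfy
\[
\sum_x|\sigma(x)|\le4,\qquad\sum_x\sigma(x)=0,\qquad\sum_xx\,\sigma(x)=0.
\]
Since the walk is a martingale, $\sigma T_t$ also has zero mass and zero mean. Put
\[
\psi_t(x)=(t+1)^{-d/2}e^{-|x|/\sqrt{t+1}}.
\]
For $\eps\ge0$, let $(\mathrm R_\eps)$ be the statement that for all $t\ge0$ and all
$x,y,w\in\Z^d$,
\[
p_t(x,y)\pq(t+1)^\eps\psi_t(y-x),\qquad
\sup_{\sigma\in\DD_w}|\sigma T_t(y)|\pq(t+1)^{\eps-1}\psi_t(y-w).
\]

\begin{proposition}\label{prop:reg}
$(\mathrm R_\eps)$ holds for every $\eps>0$. If
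\begin{equation}\label{eq:rate}
P\big(|V_r(0)-r\Sigma|>r^{5/6}\big)\le Ce^{-r^c}\quad\text{for all }r\ge1,
\end{equation}
then $(\mathrm R_0)$ holds as well.
\end{proposition}

The bound \eqref{eq:rate} will be verified in Subsection \ref{sec:boot}. The proof of the
proposition rests on the following notion, in which $\ell\ge4$ is an integer to be fixed in
Lemma \ref{lem:iter}.

\begin{definition}
Let $t^{-1/2}\le\eta\le1$. The environment is \emph{$(t,\eta)$-good} if for all $|x|\le t$
and all $t\le s\le2\ell t$,
\[
\sum_y|K_{s,t}(x,y)|\le\eta\qquad\text{and}\qquad|V_s(x)-s\Sigma|\le\eta t .
\]
\end{definition}

\begin{lemma}\label{lem:iter}
One can choose $\ell$ and $C$, depending only on $d$ and $\Sigma$, so that the following
holds. Let $\omega$ be balanced and $(\ell^j,\eta_j)$-good for all $j\ge j_0$, and put
\[
Y(t)=C\ell^{dj_0}\prod_{j\ge j_0,\ \ell^j\le t}\big(1+C\eta_j^{1/2}\big).
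\]
Then for all $t\ge1$, $x\in\Z^d$ and $\sigma\in\DD_0$,
\[
p_t(x,0)\le Y(t)\,t^{-d/2}e^{-|x|/\sqrt t},\qquad
\sum_z|\sigma T_t(z)|e^{|z|/\sqrt t}\le Y(t)\,t^{-1}.
\]
\end{lemma}

\begin{lemma}\label{lem:good}
Let $\xi:\N\to(0,1]$ satisfy $P(|V_r(0)-r\Sigma|>\xi(r)r)\le Ce^{-r^c}$ for all $r$. Put
$\zeta_t=\xi(\lfloor\sqrt t\rfloor)+t^{-1/4}$ and $\eta(t)=C_1\zeta_t^{\alpha/4}$, where
$C_1$ is a large constant that does not depend on $\xi$. Whenever $\eta(t)\le1$, the
environment is $(t,\eta(t))$-good with probability at least $1-Ce^{-t^c}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
Let $\eps>0$. By Lemma \ref{lem:cov}, we may apply Lemma \ref{lem:good} with $\xi$ an
arbitrarily small constant. Put $\eta_j=\eta(\ell^j)$, and choose $\xi$ so that
$1+C\eta_j^{1/2}\le\ell^{\eps/2}$ for all $j\ge j_*$, where $j_*$ is deterministic. Let
$j_0\ge j_*$ be the first index from which all scales are good. Then $\ell^{dj_0}\pq1$, so
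$Y(t)\pq t^{\eps/2}$. Under \eqref{eq:rate} we take $\xi(r)=r^{-1/6}$ instead. Then
$\sum_j\eta_j^{1/2}<\infty$, and $Y(t)\pq1$.

The first half of $(\mathrm R_\eps)$ now follows from Lemma \ref{lem:iter} and
stationarity. For the second half, the cases $t=0,1$ are trivial. For $t\ge2$, write
$\sigma T_t(y)=\sum_z\sigma T_a(z)p_b(z,y)$ with $a=\lfloor t/2\rfloor$ and $b=t-a$. Apply
the lemma around $w$ to the first factor and around $y$ to the second.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:iter}]
Until $\ell$ is fixed, the constants $C$ and $C_0$ do not depend on it. Suppose that
$\omega$ is $(t,\eta)$-good and $t\le s\le2\ell t$. If $|f(z)|\le e^{\kappa|z|/\sqrt t}$
for all $z$, with $|\kappa|\le1$, then for all $x$,
\begin{equation}\label{eq:Kw}
|K_{s,t}f(x)|\le C_\ell\,\eta^{1/2}\big(1+|x|/\sqrt t\big)e^{\kappa|x|/\sqrt t}.
\end{equation}
Indeed, $\sum_z|K_{s,t}(x,z)|e^{2|z-x|/\sqrt t}\le C_\ell$ by \eqref{eq:azuma}. For
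$|x|\le t$ we conclude by Cauchy--Schwarz, and for $|x|>t$ we use
$\eta^{1/2}|x|/\sqrt t\ge1$.

For each of the two bounds of the lemma we define $b(t)$ and $M(t)\le Cb(t)$, and prove
\begin{equation}\label{eq:rec}
\begin{aligned}
b(\ell t)&\le C_0M(t)+\big(C_0\ell^{-1/2}+C_\ell\eta^{1/2}\big)b(t),\\
M(\ell t)&\le M(t)+C_\ell\eta^{1/2}b(t).
\end{aligned}
\end{equation}
In both cases we put $s=(\ell-2)t$, so that $\ell t/2\le s\le\ell t$.

\emph{The heat kernel.} Let $u_t=p_t(\cdot,0)$, and put
\[
b(t)=t^{d/2}\sup_xu_t(x)e^{|x|/\sqrt t},\qquad M(t)=\sum_xu_{2t}(x).
\]
By \eqref{eq:azuma}, $u_{2t}(z)\le Cb(t)t^{-d/2}e^{-|z|/\sqrt t}$. We have
$u_{\ell t}=G_su_{2t}+K_{s,t}u_t$, and
\[
(\ell t)^{d/2}e^{|x|/\sqrt{\ell t}}\,G_su_{2t}(x)
\le C\sum_zu_{2t}(z)e^{|z|/\sqrt{\ell t}}\le CM(t)+C\ell^{-1/2}b(t).
\]
Together with \eqref{eq:Kw} for $\kappa=-1$, this gives the first line of \eqref{eq:rec}.
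For the second line, sum the identity $u_{2\ell t}=G_{s'}u_{2t}+K_{s',t}u_t$ over $x$,
where $s'=(2\ell-2)t$. Then use \eqref{eq:poisson}, \eqref{eq:Kw} and
$e^{-ct}\le C\eta^{1/2}$.

\emph{Second differences.} Let $\sigma_t=\sigma T_t$, and put
\[
b(t)=t\sum_x|\sigma_t(x)|e^{|x|/\sqrt t},\qquad
M(t)=\Big|\sum_x\sigma_t(x)\,xx^{\mathsf T}\Big|.
\]
Let $|f(z)|\le e^{|z|/\sqrt{\ell t}}$. Then
$\langle\sigma_{\ell t},f\rangle=\langle\sigma_t,G_sT_tf\rangle
+\langle\sigma_t,K_{s,t}f\rangle$.
By \eqref{eq:Kw}, the last term is at most $C_\ell\eta^{1/2}b(t)/t$.

On the parity class that carries $\sigma_t$, the function $G_sT_tf$ coincides with
$h(x)=2\sum_{z\in\LL}\varphi_s(z-x)T_tf(z)$ for a fixed parity class $\LL$. This function
is smooth on $\R^d$, and $|\nabla^ih(x)|\le C(\ell t)^{-i/2}e^{|x|/\sqrt{\ell t}}$ for
$i\le3$. Expand $h$ at $0$ to second order. Since $\sigma_t$ annihilates affine functions,
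\[
|\langle\sigma_t,h\rangle|\le\frac{CM(t)}{\ell t}
+\frac{C}{(\ell t)^{3/2}}\sum_x|\sigma_t(x)||x|^3e^{|x|/\sqrt{\ell t}}
\le\frac{CM(t)+C\ell^{-1/2}b(t)}{\ell t}.
\]
The supremum over $f$ gives the first line of \eqref{eq:rec}. Next, since $\sigma_t$ has
zero mass,
\[
\sum_x\big(\sigma_{\ell t}(x)-\sigma_t(x)\big)xx^{\mathsf T}
=\sum_x\sigma_t(x)\big[V_{(\ell-1)t}(x)-(\ell-1)t\Sigma\big].
\]
The bracket is at most $C_\ell\eta^{1/2}t(1+|x|/\sqrt t)$, both for $|x|\le t$ and for
$|x|>t$. This gives the second line.

Now fix $\ell$ with $C_0\ell^{-1/2}\le1/2$. By \eqref{eq:rec}, the quantity
$\max(b,2C_0M)$ grows by a factor of at most $1+C\eta_j^{1/2}$ between $t=\ell^j$ and
$t=\ell^{j+1}$. Finally, in both cases \eqref{eq:azuma} gives $b(t)\le Ct^{d/2}$ for all
$t$, and $b(t')\le Cb(t)$ for $t\le t'\le\ell t$. The first of these starts the iteration
and covers $t\le\ell^{j_0}$. The second covers the times between powers of $\ell$.
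\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:good}]
Put $r=\lfloor\sqrt t\rfloor$, $\xi=\xi(r)$ and $\delta=\zeta_t^{1/4}\ge t^{-1/16}$. Since
$C_1$ is large, $\delta$ is small and $t$ is large. With probability at least
$1-Ce^{-t^c}$, for every $|z|\le10\ell t$ we have $|V_r(z)-r\Sigma|\le\xi r$, and the
conclusion of Lemma \ref{lem:holder} holds around $z$. We work on this event.

Let $|x|\le t$ and $t\le s\le2\ell t$. Cut the time interval $[0,s]$ into blocks of length
$r$ and one shorter block. Orthogonality of increments gives
$|V_s(x)-s\Sigma|\le\xi s+Cr\le C\zeta_tt$.

Let $|f|\le1$ and $h=T_tf$, and let $\LL$ be the parity class that carries $p_s(x,\cdot)$.
Extend $h$ from $\LL$ to $\R^d$ by its value at a nearest point, and convolve with a smooth
bump of radius $\delta\sqrt t/2$. The resulting function $\tilde h$ satisfies
$|\nabla^i\tilde h|\le C(\delta\sqrt t)^{-i}$ for $i\le3$, and
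$|h-\tilde h|\le C\delta^\alpha$ on $\LL\cap\{|z|\le10\ell t\}$. The functions
$h_u=\tilde h*\varphi_u$, with $h_0=\tilde h$, obey the same derivative bounds. By Taylor's
formula, for $|z|\le10\ell t$,
\[
|T_rh_u(z)-h_{u+r}(z)|\le C\xi r(\delta\sqrt t)^{-2}+Cr^{3/2}(\delta\sqrt t)^{-3}.
\]
For the shorter block the error is at most $Cr(\delta\sqrt t)^{-2}$. Summing over the
blocks,
\[
|T_s\tilde h(x)-h_s(x)|\le C\xi\delta^{-2}+Ct^{-1/4}\delta^{-3}\le C\delta .
\]
Also $|G_s\tilde h(x)-h_s(x)|\le C/(\delta\sqrt t)\le C\delta$, by comparing the sum with
the integral. Hence $|K_{s,t}f(x)|=|(T_s-G_s)h(x)|\le C\delta^\alpha$, as required.
\end{proof}

\section{Concentration and the annealed kernel}\label{sec:conc}

In this section we compare $p_n$ with its mean, and the mean with the Gaussian kernel. We
then use the outcome to prove $(\mathrm R_0)$.

\subsection{Resampling one site}
Put
\[
A_n=\frac1n\sum_{t=0}^{n-1}\psi_t,\qquad B_n=\sum_{s=0}^{n-1}\frac{\psi_s}{s+1},\qquad
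a_n=\begin{cases}n^{-1/2},&d=2,\\ n^{-3/4},&d\ge3.\end{cases}
\]
In the norms of $\ell^q(\Z^d)$ we have $\|\psi_t\|_q\le C(t+1)^{-\frac d2(1-1/q)}$, and
therefore
\begin{equation}\label{eq:norms}
\|A_n\|_1\le C,\quad\|A_n\|_2+\|\psi_n\|_2\le Ca_n,\quad
\|A_n\|_\infty\le\frac{C\log n}n,\quad\|B_n\|_1\le C\log n .
\end{equation}

\begin{lemma}\label{lem:sens}
Assume $(\mathrm R_\eps)$ for some $\eps\ge0$. Let $f$ be deterministic with $|f|\le1$, and
put $F_s(w)=\inf_{b\in\R}\sum_y\psi_s(y-w)|f(y)-b|$. Then
\begin{align}
\partial_wp_n(x,y)&\pq n^{2\eps}\big[A_n(w-x)\psi_n(y-w)+\psi_n(w-x)B_n(y-w)\big],
\label{eq:dp}\\
\partial_wT_nf(x)&\pq n^{2\eps}\Big[A_n(w-x)\,(\psi_n*|f|)(w)
+\psi_n(w-x)\sum_{s=0}^{n-1}\frac{F_s(w)}{s+1}\Big],\label{eq:df}\\
T_nf(x)-ET_nf(x)&\pq n^{2\eps-1/2}\log n .\label{eq:conc}
\end{align}
If moreover $f$ is supported in a cube of side $r\le2\sqrt n$, then
\begin{equation}\label{eq:cube}
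T_nf(x)-ET_nf(x)\pq n^{2\eps-d/2}\,r^{d-1}\log n .
\end{equation}
\end{lemma}

\begin{proof}
Let $p'_t$ be the kernel of $\omega'$, and put $\sigma(w+e)=\omega'(w,e)-\omega(w,e)$. Both
environments are balanced, so $\sigma\in\DD_w$. The two one-step kernels differ only in the
row $w$, so telescoping gives
\[
\partial_wp_n(x,y)=\sum_{t=0}^{n-1}p'_t(x,w)\,\sigma T_{n-1-t}(y).
\]
Apply $(\mathrm R_\eps)$ to both factors. The terms with $t\le n/2$ give the first summand
in \eqref{eq:dp}, and the others give the second. The same computation proves
\eqref{eq:df}, because $\sigma T_s$ annihilates constants.

The sum over $s$ in \eqref{eq:df} is at most $(B_n*|f|)(w)$. Now \eqref{eq:conc} follows
from \eqref{eq:ES} and \eqref{eq:norms}. For \eqref{eq:cube}, the $\ell^2$ norm in $w$ of
the bracket in \eqref{eq:df} is at most
\[
\|A_n\|_2\|\psi_n\|_\infty\|f\|_1+\|\psi_n\|_\infty\|B_n\|_1\|f\|_2
\le Cn^{-d/2}\big(n^{-1/2}r^d+r^{d/2}\log n\big),
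\]
and $d/2\le d-1$.
\end{proof}

\subsection{The annealed local limit theorem}
Let $q_n(y)=Ep_n(0,y)$, and let $\Gamma_n=EV_n(0)$ be its covariance matrix. By
stationarity, $Ep_n(x,y)=q_n(y-x)$. The reflected environment $\omega(-x,-e)$ has law $P$,
so $q_n$ is symmetric.

\begin{proposition}\label{prop:ann}
For every $\eps>0$,
\[
|\Gamma_n-n\Sigma|\le Cn^\eps,\qquad\sup_y|q_n(y)-g_n(0,y)|\le Cn^{-d/2-1+\eps}.
\]
\end{proposition}

\begin{proof}
We use $(\mathrm R_\eps)$ for arbitrarily small $\eps>0$, and absorb logarithms and fixed
multiples of $\eps$ into $\eps$.

\emph{Step 1: an approximate semigroup.} Let $n\ge2$, $a=\lfloor n/2\rfloor$, $b=n-a$ and
$r_n=q_n-q_a*q_b$. Then $r_n(y)=\sum_z\Cov(p_a(0,z),p_b(z,y))$. Drop the index $n$ from
$A_n$, $B_n$ and $\psi_n$. By \eqref{eq:cov} and \eqref{eq:dp}, $|r_n(y)|$ is at most
$Cn^\eps$ times
\[
\sum_{w,z}\big[A(w)\psi(z-w)+\psi(w)B(z-w)\big]\big[A(w-z)\psi(y-w)+\psi(w-z)B(y-w)\big].
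\]
The variable $z$ enters only through $z-w$, so the sum is at most
\[
\|A*\psi\|_\infty^2+2\|A*B\|_\infty\|\psi*\psi\|_\infty+\|\psi*B\|_\infty^2
\le C\big(n^{-d}+n^{-d/2-1}\big)\log^2n .
\]
Since $d\ge2$, and since \eqref{eq:azuma} disposes of the region $|y|>\sqrt n\log n$, we get
\begin{equation}\label{eq:rn}
\|r_n\|_\infty\le Cn^{-d/2-1+\eps},\qquad
\sum_y|y|^i|r_n(y)|\le Cn^{i/2-1+\eps}\quad(i=2,4).
\end{equation}
In particular, $J_n=\Gamma_n-\Gamma_a-\Gamma_b$ satisfies $|J_n|\le Cn^\eps$. By Lemma
\ref{lem:cov}, $\Gamma_n/n\to\Sigma$. Summing
$|\Gamma_{2m}/(2m)-\Gamma_m/m|\le Cm^{\eps-1}$ over $m=n,2n,4n,\dots$ proves the first
claim.

\emph{Step 2: low frequencies.} Let $\hat q_n$ be the characteristic function of $q_n$, and
put $\gamma_n(\theta)=e^{-\theta\cdot\Gamma_n\theta/2}$. The function $r_n$ is symmetric and
has zero mass. So by \eqref{eq:rn}, for all $\theta$,
\[
\hat q_n-\hat q_a\hat q_b=-\tfrac12\theta\cdot J_n\theta+O(n^{1+\eps}|\theta|^4).
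\]
By the mean value theorem, $\gamma_n-\gamma_a\gamma_b$ has the same expansion. Hence
\[
|\hat q_n-\gamma_n|\le|\hat q_a-\gamma_a|+|\hat q_b-\gamma_b|+Cn^{1+\eps}|\theta|^4 .
\]
Since $|\hat q_1-\gamma_1|\le C|\theta|^4$ and
$a^{1+\eps}+b^{1+\eps}\le(2/3)^\eps n^{1+\eps}$, induction gives
$|\hat q_n-\gamma_n|\le Cn^{1+\eps}|\theta|^4$. Therefore
\begin{equation}\label{eq:low}
\big|\hat q_n(\theta)-e^{-n\theta\cdot\Sigma\theta/2}\big|
\le C\big(n^\eps|\theta|^2+n^{1+\eps}|\theta|^4\big).
\end{equation}

\emph{Step 3: high frequencies.} Let $v=\pm e_i\pm e_j$, where $i=j$ is allowed. We have
$q_n(y)=Ep_n(-y,0)$ and $\delta_{x+v}+\delta_{x-v}-2\delta_x\in\DD_x$. So
$(\mathrm R_\eps)$ gives
\[
\sum_y|q_n(y+v)+q_n(y-v)-2q_n(y)|\le Cn^{\eps-1},
\]
and thus $(1-\cos\theta\cdot v)|\hat q_n(\theta)|\le Cn^{\eps-1}$. The vectors $v$ generate
the even sublattice. Let $\mathcal V$ be the Voronoi cell around $0$ of the lattice
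$\{\theta:\theta\cdot v\in2\pi\Z\text{ for all }v\}$. On $\mathcal V$ we have
$\max_v(1-\cos\theta\cdot v)\ge c|\theta|^2$, so
\begin{equation}\label{eq:high}
|\hat q_n(\theta)|\le Cn^{\eps-1}|\theta|^{-2}\qquad(\theta\in\mathcal V).
\end{equation}

\emph{Step 4: inversion.} Now fix $\eps$, and fix a power of two $m$ with $m\eps\ge d/2+1$.
Let $n$ be large. Repeated use of \eqref{eq:rn} shows that $q_n$ is uniformly within
$Cn^{-d/2-1+\eps}$ of $q^*=q_{n_1}*\dots*q_{n_m}$, where $\sum n_i=n$ and $|n_i-n/m|\le1$.
For $y\equiv n$,
\[
q^*(y)=\frac2{(2\pi)^d}\int_{\mathcal V}e^{-\mathrm i\theta\cdot y}
\prod_{i=1}^m\hat q_{n_i}(\theta)\,d\theta .
\]
For $|\theta|\le n^{\eps-1/2}$ the product is within $Cn^{5\eps-1}$ of
$e^{-n\theta\cdot\Sigma\theta/2}$, by \eqref{eq:low}. On the rest of $\mathcal V$ it is at
most $Cn^{-m\eps}$, by \eqref{eq:high}. Hence
$|q^*(y)-2\varphi_n(y)|\le Cn^{-d/2-1+(d+5)\eps}$. For $y\not\equiv n$, both $q_n(y)$ and
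$g_n(0,y)$ vanish. Since $\eps$ was arbitrary, the proof is complete.
\end{proof}

\subsection{The bootstrap}\label{sec:boot}

\begin{proposition}\label{prop:R0}
$(\mathrm R_0)$ holds. Moreover, for $t\ge1$ and $v=\pm e_i\pm e_j$,
\begin{equation}\label{eq:lip}
p_t(x+v,y)-p_t(x,y)\pq t^{-1/2}\psi_t(y-x).
\end{equation}
\end{proposition}

\begin{proof}
Apply \eqref{eq:conc}, with a small $\eps>0$, to the functions
$y_i^2\one_{\{|y|\le\sqrt r\log r\}}/(r\log^2r)$. Together with \eqref{eq:azuma} this gives
$V_r(0)-\Gamma_r\pq r^{2/3}$. By Proposition \ref{prop:ann}, $V_r(0)-r\Sigma\pq r^{2/3}$.
This implies \eqref{eq:rate}, so $(\mathrm R_0)$ holds by Proposition \ref{prop:reg}.

For \eqref{eq:lip}, put $h(i)=p_t(x+iv,y)$ and $m=\lceil\sqrt t\,\rceil$. Then
\[
m\big(h(1)-h(0)\big)=h(m)-h(0)-\sum_{i=1}^{m-1}(m-i)\big(h(i+1)-2h(i)+h(i-1)\big),
\]
and by $(\mathrm R_0)$ the right side is $\pq\psi_t(y-x)$.
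\end{proof}

From now on we use Lemma \ref{lem:sens} with $\eps=0$.

\section{Proof of Theorem \ref{thm:BE}}\label{sec:BE}

In this section we combine the annealed estimate with a chaining argument for the
fluctuations. Put $Z(f)=T_nf(0)-ET_nf(0)$, and let $\lambda$ be the measure on $\Z^d$ with
weights $\lambda(y)=n^{-d/2}e^{-|y|/(2\sqrt{n+1})}$. Its total mass lies between two
positive constants.

\begin{lemma}\label{lem:incr}
Let $f=\one_S$ or $f=\one_S-\one_{S'}$ with $S,S'\in\PP_k$, and put
$\beta=\sum_y\lambda(y)|f(y)|$. Then $Z(f)\pq a_n\beta^{1/4}$.
\end{lemma}

\begin{proof}
By \eqref{eq:ES}, it is enough to bound the $\ell^2$ norms in $w$ of the two terms in
\eqref{eq:df}, with $x=0$. We have $(\psi_n*|f|)(w)\le C\beta e^{|w|/(2\sqrt{n+1})}$. The
weighted kernel $A_n(w)e^{|w|/(2\sqrt{n+1})}$ still has $\ell^2$ norm at most $Ca_n$. So
the first term contributes at most $Ca_n\beta\le Ca_n\beta^{1/4}$.

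For the second term we bound $F_s$ in two ways. Taking $b=0$ in its definition and using
$\psi_n*\psi_s\le C\lambda$ gives $\sum_w\psi_n(w)F_s(w)\le C\beta$. Taking $b=f(w)$ gives
$F_s(w)\le Ce^{-\dist(w,\Pi)/(2\sqrt{s+1})}$, where $\Pi$ is the union of the at most $2k$
hyperplanes that define $S$ and $S'$. Hence $\sum_w\psi_n(w)F_s(w)\le C\sqrt{(s+1)/n}$.
Since $F_s\le C$ and $\psi_n\le n^{-d/2}$, the geometric mean of the two bounds yields
\[
\|\psi_nF_s\|_2\le Cn^{-d/4}\Big(\sum_w\psi_n(w)F_s(w)\Big)^{1/2}
\le Ca_n\beta^{1/4}\Big(\frac{s+1}n\Big)^{1/8}.
\]
Divide by $s+1$ and sum over $s<n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BE}]
The class $\PP_k$ has finite Vapnik--Chervonenkis dimension, so its covering numbers in
$L^1$ of any probability measure are polynomial, uniformly in the measure
\cite[Theorem 2.6.4]{VW}. Thus for each $j\ge0$ there is a subclass of at most $C2^{Cj}$
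sets which contains, for every $S\in\PP_k$, a set $S_j$ with
$\lambda(S\triangle S_j)\le2^{-j}$. The functional $Z$ involves only finitely many sites,
so $Z(\one_{S_j})=Z(\one_S)$ for large $j$. Telescoping in $j$, and using Lemma
\ref{lem:incr} and \eqref{eq:max}, we get
\[
Z^*_n:=\sup_{S\in\PP_k}|Z(\one_S)|\pq a_n\sum_{j\ge0}(j+1)^C2^{-j/4}\le Ca_n .
\]

By Proposition \ref{prop:ann} and \eqref{eq:azuma},
$\sum_y|q_n(y)-g_n(0,y)|\le Cn^{-1/2}$. For $S\in\PP_k$, the sum $\sum_{y\in S}g_n(0,y)$ is
a Riemann sum for $\int_S\varphi_n$. Its error is $O(n^{-1/2})$, because the cells cut by
$\partial S$ lie within a bounded distance of $k$ hyperplanes. Since $\PP_k$ is invariant
under dilations,
\[
D_n\le Cn^{-1/2}+Z_n^* .
\]
This proves the tail bound. For $d\ge3$ we have $Z_n^*\pq n^{-3/4}$, and the almost sure
bound follows from the Borel--Cantelli lemma.

Finally, $P^0_\omega(X_n\cdot e_1\le r)$ is constant for $r\in[0,1)$, while its Gaussian
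counterpart increases by at least $cn^{-1/2}$ on that interval. Hence $D_n\ge cn^{-1/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm:LLT}}\label{sec:LLT}

In this section we bound $K_{s,t}$ pointwise and then sum these errors over dyadic scales.
A \emph{dyadic cube} of side $r=2^j$ is a translate of $[0,r)^d$ by a vector in $r\Z^d$.

\begin{lemma}\label{lem:K}
For $1\le t\le s\le3t$,
\[
K_{s,t}(x,y)\pq t^{-(d+1)/2}\log^2t,\qquad
\sum_x|K_{s,t}(x,y)|\big(\sqrt t+|x-y|\big)\pq(\log t)^C .
\]
\end{lemma}

\begin{proof}
Let $\kappa=p_s(x,\cdot)-g_s(x,\cdot)$, let $\LL$ be the parity class that carries it, and
let $h=p_t(\cdot,y)$. Then $K_{s,t}(x,y)=\langle\kappa,h\rangle$. Let $R$ be the power of
two in $[\sqrt t,2\sqrt t)$. By \eqref{eq:cube} and Proposition \ref{prop:ann}, every
dyadic cube $\Delta$ of side $r\le R$ satisfies
\[
\kappa(\Delta)\pq t^{-d/2}r^{d-1}\log t .
\]
In each dyadic cube $\Delta$ that meets $\LL$, fix a point $z_\Delta\in\LL$. Let $h_r$ equal
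$h(z_\Delta)$ on each such cube of side $r$. On $\LL$ we have
$h=h_R+\sum_{r<R}(h_r-h_{2r})$, where $r$ runs over powers of two.

On a cube $\Delta$ of side $r$, the function $h_r-h_{2r}$ is constant, and by
\eqref{eq:lip} it is $\pq rt^{-1/2}\psi_t(z_\Delta-y)$. Also $h_R\pq\psi_t(z_\Delta-y)$ on
a cube of side $R$. The sum of $\psi_t(z_\Delta-y)$ over the cubes of side $r$ is at most
$Cr^{-d}$. So each of the $O(\log t)$ scales contributes $\pq t^{-(d+1)/2}\log t$ to
$\langle\kappa,h\rangle$, which proves the first bound.

The second bound follows by using the first for $|x-y|\le\sqrt t\log t$, and elsewhere the
estimate $|K_{s,t}(x,y)|\le Ce^{-c|x-y|^2/t}$, which comes from \eqref{eq:azuma}.
\end{proof}

Put $\rho_t(y)=\sum_xp_t(x,y)$. By $(\mathrm R_0)$, $\rho_t(y)\pq1$.

\begin{lemma}\label{lem:rho}
We have $\rho_t(y)-\rho(y)\pq t^{-1/2}(\log t)^C$. In particular $\rho(y)\pq1$. Almost
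surely, $\sum_x\rho(x)p_t(x,y)=\rho(y)$ for all $t$ and $y$.
\end{lemma}

\begin{proof}
Sum $T_{s+t}=G_sT_t+K_{s,t}$ over the starting point. By \eqref{eq:poisson} and Lemma
\ref{lem:K}, $\rho_{s+t}(y)-\rho_t(y)\pq t^{-1/2}(\log t)^C$ for $t\le s\le3t$. If
$t\le t'\le2t$, this compares both $\rho_t$ and $\rho_{t'}$ with $\rho_{4t}$. So
$\rho_t(y)$ converges in every $L^p(P)$, at the stated rate, to a stationary field
$\rho_\infty(y)\ge0$.

By stationarity $E\rho_t(0)=1$, and clearly $\rho_{t+1}(y)=\sum_x\rho_t(x)p_1(x,y)$. Both
identities pass to the limit. They say that $\rho_\infty(0)\,dP$ is an invariant
probability measure for the environment seen from the walker. By the uniqueness proved in
\cite{BD}, $\rho_\infty=\rho$.
\end{proof}

\begin{proposition}\label{prop:LLT}
For all $n\ge1$ and $x,y\in\Z^d$,
\[
p_n(x,y)-\rho(y)g_n(x,y)\pq n^{-(d+1)/2}(\log n)^C.
\]
For every parity class $\LL$ and every dyadic cube $\Delta$ of side $r\ge2$,
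\[
2\sum_{y\in\Delta\cap\LL}\rho(y)-r^d\pq r^{d-1}(\log r)^C .
\]
\end{proposition}

\begin{proof}
We may assume that $n$ is large. Define $n=n_J>n_{J-1}>\dots>n_0$ by
$n_{j-1}=\lfloor n_j/2\rfloor$, stopping at the last term that is at least $\log^2n$. Put
$u_j=p_{n_j}(\cdot,y)$ and $k_0=u_0$, and for $j\ge1$ put
\[
k_j=u_j-G_{n_j-n_{j-1}}u_{j-1}=K_{n_j-n_{j-1},\,n_{j-1}}(\cdot,y).
\]
Telescope the functions $G_{n-n_j}u_j$. By \eqref{eq:semi} and \eqref{eq:poisson},
\[
u_J(x)=\sum_{j=0}^JG_{n-n_j}k_j(x),\qquad\sum_{j<J}\sum_zk_j(z)=\rho_{n_{J-1}}(y),
\]
both up to errors $\pq e^{-c\log^2n}$.

The term $j=J$ is $k_J(x)\pq n^{-(d+1)/2}\log^2n$. For $j<J$, the function $k_j$ is carried
by the points $z$ with $z-y\equiv n_j$, and for these
\[
|g_{n-n_j}(x,z)-g_n(x,y)|\le Cn^{-(d+1)/2}\big(\sqrt{n_j}+|z-y|\big).
\]
Moreover $\sum_z|k_j(z)|(\sqrt{n_j}+|z-y|)\pq(\log n)^C$. This is Lemma \ref{lem:K} for
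$j\ge1$, and follows from $(\mathrm R_0)$ for $j=0$. Hence
\[
u_J(x)-g_n(x,y)\rho_{n_{J-1}}(y)\pq n^{-(d+1)/2}(\log n)^C,
\]
and Lemma \ref{lem:rho} gives the first claim.

For the second claim, take $t=r^2$, $x\in\Delta\cap\LL$ and
$f=\one_\Delta/\varphi_t(\cdot-x)$, so that $|f|\le Cr^d\one_\Delta$. By the first claim,
\[
T_tf(x)-2\sum_{y\in\Delta\cap\LL}\rho(y)\pq r^{d-1}(\log r)^C.
\]
By \eqref{eq:cube} and Proposition \ref{prop:ann}, $T_tf(x)-r^d\pq r^{d-1}\log r$.
\end{proof}

In the rest of the paper $n$ is large, $L=\log n$, and $\Lambda$ denotes a quantity of the
form $L^C$. Its exponent depends only on $d$ and $P$, and may change from line to line.

\begin{lemma}\label{lem:event}
There is an event $\Omega_n$ with $P(\Omega_n)\ge1-n^{-2}$ on which, for all $x\in\Z^d$,
$|y|\le n^2$ and $1\le t\le n$,
\begin{gather}
\rho(y)\le\Lambda,\qquad|\rho_t(y)-\rho(y)|\le\Lambda t^{-1/2},\label{eq:Oa}\\
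|p_t(x,y)-\rho(y)g_t(x,y)|+|K_{t,t}(x,y)|\le\Lambda t^{-(d+1)/2}e^{-|x-y|/(L\sqrt t)},
\label{eq:Ob}
\end{gather}
and on which, for both parity classes $\LL$ and all dyadic cubes $\Delta\subset\{|y|\le
n^2\}$ of side $r\ge2$,
\begin{equation}\label{eq:Oc}
\Big|2\sum_{y\in\Delta\cap\LL}\rho(y)-r^d\Big|\le\Lambda r^{d-1}.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemmas \ref{lem:K} and \ref{lem:rho} and Proposition \ref{prop:LLT}, with a union
bound over polynomially many choices of the parameters. In \eqref{eq:Ob} this covers
$|x-y|\le L\sqrt t$. For the other $x$, the left side of \eqref{eq:Ob} is at most
$\Lambda e^{-c|x-y|^2/t}$ by \eqref{eq:azuma} and \eqref{eq:Oa}, which is enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LLT}]
The tail bound for $\rho$ is contained in Lemma \ref{lem:rho}. By the Borel--Cantelli
lemma, almost surely $\Omega_n$ occurs for all large $n$, and $\rho(y)\le|y|$ for all large
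$|y|$. Use \eqref{eq:Ob} with $t=n$ and $x=0$ for $|y|\le n^2$. For $|y|>n^2$ we have
$p_n(0,y)=0$, and the sum of $\rho(y)g_n(0,y)$ over these $y$ is exponentially small.
\end{proof}

\section{Proof of Theorem \ref{thm:strong}}\label{sec:strong}

In this section $n$ is a large power of two and $\omega\in\Omega_n$ is fixed. We first turn
\eqref{eq:Ob} into an estimate with small relative error. This describes the midpoint of a
bridge of the walk. We then couple each midpoint with a Gaussian vector.

\subsection{Relative error in the local limit theorem}
Without ellipticity, $\rho$ may vanish or be arbitrarily small, so we need an error term
that scales with $\rho$. Put $\tilde\rho(y)=\rho(y)+n^{-d-11}$.

\begin{lemma}\label{lem:ratio}
There is a power of two $m_0\in[L^2,\Lambda]$ such that the following holds for $|y|\le4n$
and $m_0\le m\le n$. We have $p_m(x,y)\le\Lambda\tilde\rho(y)$ for all $x$. If $m$ is a
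power of two and $|x-y|\le4L\sqrt m$, then
\begin{equation}\label{eq:ratio}
|p_m(x,y)-\rho(y)g_m(x,y)|\le\Lambda m^{-1/2}\tilde\rho(y)\,g_m(x,y).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} By \eqref{eq:Oa} there is $s_0\le\Lambda$ with $\rho_{s_0}(w)\le\rho(w)+1/2$
for all $|w|\le n^2$. Since $\rho$ is invariant, for $t\le n$,
\[
\rho_{t+s_0}(y)=\sum_w\rho_{s_0}(w)p_t(w,y)\le\rho(y)+\tfrac12\rho_t(y).
\]
Start from $\rho_0=1$ and iterate $(d+11)\log_2n$ times. We obtain $t_0\le\Lambda$ with
$\rho_{t_0}(y)\le2\tilde\rho(y)$.

\emph{Step 2.} Let $t_0^2\le t\le n$. By the invariance of $\rho$ again,
\[
p_t(x,y)-\rho(y)g_t(x,y)=\sum_w\big[p_{t-t_0}(x,w)-\rho(w)g_t(x,y)\big]p_{t_0}(w,y).
\]
Only points with $|w-y|\le t_0$ and $w-y\equiv t_0$ contribute. For these,
\[
|g_{t-t_0}(x,w)-g_t(x,y)|\le Ct_0t^{-(d+1)/2}e^{-|x-y|/\sqrt t}.
\]
So \eqref{eq:Oa}, \eqref{eq:Ob} and Step 1 give
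\begin{equation}\label{eq:rel}
|p_t(x,y)-\rho(y)g_t(x,y)|\le\Lambda\tilde\rho(y)\,t^{-(d+1)/2}e^{-|x-y|/(L\sqrt t)}.
\end{equation}
This implies the first claim.

\emph{Step 3.} We use an exponential tilt to reach distances of order $L\sqrt m$. Let $N$
be the power of two in $[L^6,2L^6)$, and put $s=m/N$. We take $m_0$ so large that
$s\ge t_0^2$. Fix $x$ with $|x-y|\le4L\sqrt m$ and $x-y\equiv m$; for the other parity both
sides of \eqref{eq:ratio} vanish. Put
\[
\theta=\Sigma^{-1}(x-y)/m,\qquad\beta=e^{s\theta\cdot\Sigma\theta/2},\qquad
\|f\|=\sup_z|f(z)|e^{\theta\cdot(z-y)}.
\]
Then $|\theta|\le C/(L^2\sqrt s)\le1/(4L\sqrt s)$.

Let $\delta=\Lambda s^{-1/2}$, with a large enough exponent in $\Lambda$. By
\eqref{eq:poisson}, $\|G_sf\|\le\beta(1+\delta)\|f\|$. By \eqref{eq:Ob},
$\|K_{s,s}f\|\le\delta\|f\|$ if $f$ is supported in $\{|z|\le n^2\}$. Finally,
$\|g_{js}(\cdot,y)\|\le Cs^{-d/2}\beta^j$ for $j\ge1$.

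Let $h_j=p_{js}(\cdot,y)$ and $f_j=h_j-\rho(y)g_{js}(\cdot,y)$. Since
$h_{j+1}=G_sh_j+K_{s,s}h_{j-1}$, we have for $2\le j<N$
\[
f_{j+1}=G_sf_j+K_{s,s}h_{j-1}+\rho(y)\big(G_sg_{js}(\cdot,y)-g_{(j+1)s}(\cdot,y)\big).
\]
The last term is controlled by \eqref{eq:semi}. So the numbers
$b_j=\beta^{-j}s^{d/2}\|f_j\|/\tilde\rho(y)$ satisfy
\[
b_{j+1}\le(1+\delta)b_j+\delta b_{j-1}+C\delta ,
\]
and $b_1,b_2\le\delta$ by \eqref{eq:rel}. Enlarge $m_0$ so that $N\delta\le1$. Then
$b_N\le CN\delta$. Since $\beta^Ne^{-\theta\cdot(x-y)}=e^{-(x-y)\cdot\Sigma^{-1}(x-y)/(2m)}$,
we conclude that
\[
|f_N(x)|\le CN^{1+d/2}\delta\,\tilde\rho(y)g_m(x,y),
\]
which is \eqref{eq:ratio}.
\end{proof}

We enlarge $m_0$ once more, so that the factor $\Lambda m^{-1/2}$ in \eqref{eq:ratio} is at
most $1/2$ for $m\ge m_0$.

\subsection{A transport estimate}

\begin{lemma}\label{lem:transport}
Let $m_0\le m\le n$, $v\in\{m/2,m\}$ and $\bar x\in\R^d$ with $|\bar x|\le2n$. Put
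$\phi=\varphi_v(\cdot-\bar x)$. Let $\mu$ be a probability measure on a parity class $\LL$
such that
\begin{gather}
\mu\big(|y-\bar x|>L\sqrt m\big)\le n^{-10},\label{eq:tail}\\
|\mu(y)-2\rho(y)\phi(y)|\le\Lambda m^{-1/2}\phi(y)
\quad\text{for }y\in\LL,\ |y-\bar x|\le3L\sqrt m .\label{eq:dens}
\end{gather}
Then $\mu$ can be coupled with the Gaussian measure $\gamma=\phi(u)\,du$ so that the two
samples are within distance $\Lambda$, except with probability $Cn^{-10}$.
\end{lemma}

\begin{proof}
For $u\in y+[0,1)^d$, put $\kappa(u)=2\rho(y)\one_\LL(y)$. Let $\tilde\mu$ be the measure
with density $\mu(y)$ on $y+[0,1)^d$. It is enough to couple $\tilde\mu$ with $\gamma$. Let
$U$ be the ball of radius $2L\sqrt m$ around $\bar x$. By \eqref{eq:dens} and
\eqref{eq:Oa}, the density of $\tilde\mu$ on $U$ is $(\kappa+O(\Lambda m^{-1/2}))\phi$.

\emph{Step 1.} We claim that every Lipschitz function $F$ supported in $U$ satisfies
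\begin{equation}\label{eq:flux}
\Big|\int F\,(\kappa-1)\Big|\le\Lambda\int|\nabla F| .
\end{equation}
Let $F_r$ be the function obtained by averaging $F$ over dyadic cubes of side $r$, and let
$R$ be the largest power of two not exceeding $L\sqrt m$. Since $\kappa$ is constant on
unit cubes, we may replace $F$ on the left by $F_1=F_R+\sum_{r<R}(F_r-F_{2r})$. By
\eqref{eq:Oa} and \eqref{eq:Oc}, the average of $\kappa-1$ over a relevant dyadic cube of
side $r$ is at most $\Lambda/r$ in absolute value. By Poincar\'e's inequality,
$\|F_r-F_{2r}\|_{L^1}\le Cr\|\nabla F\|_{L^1}$ and $\|F_R\|_{L^1}\le CR\|\nabla F\|_{L^1}$.
Summing over the $O(L)$ scales gives \eqref{eq:flux}.

\emph{Step 2.} Let $f:\R^d\to[0,1]$ be Lipschitz, and put $f_0=f-\gamma(f)$. Let
$\chi:\R^d\to[0,1]$ be a cutoff that is supported in $U$, equals $1$ within distance
$\frac32L\sqrt m$ of $\bar x$, and satisfies $|\nabla\chi|\le Cm^{-1/2}$. By
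\eqref{eq:tail} and $\gamma(f_0)=0$,
\[
\tilde\mu(f)-\gamma(f)=\tilde\mu(f_0)
=\int\chi f_0\phi\,(\kappa-1)+O(\Lambda m^{-1/2})\int|f_0|\,d\gamma+O(n^{-10}).
\]
Apply \eqref{eq:flux} to $F=\chi f_0\phi$, noting that $|\nabla\phi|\le CLm^{-1/2}\phi$ on
$U$. Then use the Gaussian Poincar\'e inequality in $L^1$, namely
$\int|f_0|\,d\gamma\le C\sqrt m\int|\nabla f|\,d\gamma$ (see \cite{Pis}). We get, for some
$\Lambda_1=L^C$,
\[
\tilde\mu(f)\le\int\big(f+\Lambda_1|\nabla f|\big)\,d\gamma+Cn^{-10}.
\]

\emph{Step 3.} Let $S$ be a closed set, let $w=\Lambda_1L^2$, and let $S^w$ be the closed
$w$-neighborhood of $S$. Take
\[
f(u)=\big(1-e^{(\dist(u,S)-w)/\Lambda_1}\big)^+.
\]
Then $f\ge1-e^{-L^2}$ on $S$, and $f+\Lambda_1|\nabla f|\le\one_{S^w}$ almost everywhere.
Hence $\tilde\mu(S)\le\gamma(S^w)+Cn^{-10}$. By Strassen's theorem \cite{Str}, the validity
of this bound for all closed $S$ gives a coupling in which the distance exceeds $w$ with
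probability at most $Cn^{-10}$.
\end{proof}

\subsection{The dyadic coupling}

\begin{proposition}\label{prop:coupling}
For every $|x_0|\le n$, the walk under $P^{x_0}_\omega$ can be coupled with $W$ so that
\[
\Pr\Big(\sup_{t\le n}|X_t-x_0-W_t|>\Lambda\Big)\le n^{-2}.
\]
\end{proposition}

\begin{proof}
Consider an interval $I=[a,a+2m]\subset[0,n]$, where $m\ge m_0$ is a power of two and $a$
is a multiple of $2m$. Given $X_a=x$ and $X_{a+2m}=z$, the midpoint $X_{a+m}$ has the law
\[
\mu_I(y)=\frac{p_m(x,y)\,p_m(y,z)}{p_{2m}(x,z)} .
\]
Put $\bar x=(x+z)/2$ and $Y_I=X_{a+m}-\bar x$. Call $I$ \emph{regular} if
$|x-z|\le L\sqrt m$, $\rho(z)\ge n^{-d-11}$, and $\mu_I$ satisfies \eqref{eq:tail}.

The first condition fails with probability at most $Ce^{-cL^2}$, by \eqref{eq:azuma}. The
second fails with probability at most $\Lambda n^{-d-11}(2n+1)^d$, by the first claim of
Lemma \ref{lem:ratio}. Also $P^{x_0}_\omega(|Y_I|>L\sqrt m)\le Ce^{-cL^2}$, so by Markov's
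inequality the third fails with probability at most $Cn^{10}e^{-cL^2}$. Thus $I$ is regular
except with probability $n^{-10}$.

Let $I$ be regular. Let $|y-\bar x|\le3L\sqrt m$ with $y-x\equiv m$, and write
$\delta=\Lambda m^{-1/2}$. Since $\tilde\rho(y)\le\Lambda$ and $\tilde\rho(z)\le2\rho(z)$,
the estimate \eqref{eq:ratio} gives
\begin{gather*}
p_m(x,y)=(\rho(y)+O(\delta))\,g_m(x,y),\qquad p_m(y,z)=\rho(z)(1+O(\delta))\,g_m(y,z),\\
p_{2m}(x,z)=\rho(z)(1+O(\delta))\,g_{2m}(x,z).
\end{gather*}
We take $m_0$ large enough that the last $O(\delta)$ is at most $1/2$ in absolute value.
The factor $\rho(z)$ cancels in $\mu_I$, and
$g_m(x,y)g_m(y,z)/g_{2m}(x,z)=2\varphi_{m/2}(y-\bar x)$. So $\mu_I$ satisfies
\eqref{eq:dens} with $v=m/2$. In the same way, the law of $X_n$ satisfies the hypotheses of
Lemma \ref{lem:transport} with $v=m=n$ and $\bar x=x_0$.

We now construct $W$ from the walk and from independent uniform random variables. First
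couple $W_n$ with $X_n-x_0$ by Lemma \ref{lem:transport}. Then treat the levels
$m=n/2,n/4,\dots,m_0$ in turn. Let $\mathcal G_m$ be generated by the positions of the walk
at multiples of $2m$ and by the Gaussian vectors constructed at earlier levels. By the
Markov property, given $\mathcal G_m$ the midpoints of level $m$ are independent with laws
$\mu_I$. For each $I$ of this level, use a fresh uniform variable to define $Z_I$ with
conditional law $N(0,m\Sigma/2)$. If $I$ is regular, $Z_I$ is coupled with $Y_I$ by Lemma
\ref{lem:transport}. Otherwise it is sampled independently.

Given $\mathcal G_m$, the vectors $Z_I$ of level $m$ are i.i.d.\ with a law that does not
depend on the conditioning. Hence $W_n$ and all the $Z_I$ are independent. Put
\[
W_{a+m}=\tfrac12(W_a+W_{a+2m})+Z_I,
\]
and fill the intervals of length $m_0$ with independent Brownian bridges. This is L\'evy's
construction, so $W$ is a Brownian motion with covariance $\Sigma$.

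There are at most $n$ intervals. So, except with probability $Cn^{-9}$, we have
$|X_n-x_0-W_n|\le\Lambda$ and $|Y_I-Z_I|\le\Lambda$ for all $I$. The error at a midpoint is
the average of the errors at the two endpoints plus $Y_I-Z_I$. So the error at multiples of
$m_0$ is at most $\Lambda(1+\log_2n)$. Between consecutive multiples the walk moves by at
most $m_0$, and so does $W$, except with probability $Cne^{-cm_0}$. Since
$L^2\le m_0\le\Lambda$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
Almost surely, $\omega\in\Omega_n$ for all large $n$. Part (2) follows from Proposition
\ref{prop:coupling} with $x_0=0$ and $n$ the power of two in $[N,2N)$.

For part (1), run $X$ and $W$ independently up to a large power of two. For each subsequent
$n=2^j$, conditionally on the past, couple the increments on $[n,2n]$ by Proposition
\ref{prop:coupling} with $x_0=X_n$. This is allowed because $|X_n|\le n$. The conditional
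law of the increments of $W$ is always Wiener measure with covariance $\Sigma$, so $W$ is a
Brownian motion. By the Borel--Cantelli lemma, the $j$-th block adds at most $j^C$ to the
error for all large $j$. Summing over $j$ proves (1).

Part (3) is the classical Erd\H os--R\'enyi argument. Let $m=\lceil c\log n\rceil$, with
$c$ so small that $\Pr(W_m\cdot e_1\ge3m)\ge n^{-1/2}$ for large $n$. By independence and
the Borel--Cantelli lemma, almost surely for all large $n$, the process $W$ moves by at
least $3m$ over one of $\lfloor n/m\rfloor$ disjoint intervals of length $m$ in $[0,n]$.
The walk moves by at most $m$ over that interval. So $|X-W|\ge m$ at one of its endpoints.
\end{proof}

\section{Concluding remarks}

We close with some comments on what is left open.

\begin{remark}
We have not proved Theorem \ref{thm:strong}(1) with $C=1$, which would match both part (3)
and the bound of \cite{KMT}. Our exponent depends on the unspecified stretched exponential
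rates in Theorems \ref{thm:BCDG} and \ref{thm:BC}, and further logarithms are lost in the
sums over scales.
\end{remark}

\begin{remark}
For $d=2$, our bound on the fluctuations in Section \ref{sec:BE} has the same order
$n^{-1/2}$ as the lattice effect. So in this dimension the almost sure consequence of
Theorem \ref{thm:BE} is only $D_n\le n^{-1/2}(\log n)^C$ for large $n$. We do not know the
exact almost sure order. Likewise, for the class of all convex sets we only get the bound
$n^{-1/2}(\log n)^C$, which follows in every dimension from Proposition
\ref{prop:coupling}.
\end{remark}

\begin{remark}
Berger and Deuschel \cite{BD} ask for large-scale heat kernel bounds of Aronson type. Lemma
\ref{lem:ratio} gives Gaussian asymptotics with small relative error at dyadic times $m$,
up to distance of order $\sqrt m\log m$, at sites where $\rho$ is not too small. Bounds in
the whole range of distances are not addressed here.
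\end{remark}

\end{document}
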